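\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{defin}{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Security and flatness]
{Connecting geodesics and flatness of secure Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
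A Riemannian manifold is secure if, for any two of its points, some finite set
meets all the geodesics connecting them. We prove that a complete Riemannian
manifold of finite volume is secure if and only if it is flat. For compact
manifolds this was conjectured by Burns and Gutkin and by Lafont and Schmidt.
\end{abstract}

\maketitle

\section{Introduction: The problem and the main results} \label{intro}

Throughout the paper $M$ is a connected, complete, $C^\infty$ Riemannian
manifold of dimension $n\ge 2$. Geodesics have unit speed. We adopt the
terminology of Gutkin and Schroeder \cite{GS}. A {\em configuration} is a pair of
points $x,y\in M$, which may coincide. A geodesic segment {\em connects} $x$ and
$y$ if these points are its endpoints and neither of them lies in its interior.

\begin{defin} \label{secure_def}
A {\em blocking set} for a configuration $\{x,y\}$ is a subset of
$M\setminus\{x,y\}$ that meets every geodesic connecting $x$ and $y$. A
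configuration with a finite blocking set is {\em secure}. The manifold is
{\em secure} if all of its configurations are, and {\em uniformly secure} if the
blocking sets can be chosen with bounded cardinality.
\end{defin}

These notions come from polygonal billiards \cite{Gu}; security is also called
the finite blocking property. In a flat $n$-torus the geodesics between two given
points have at most $2^n$ distinct midpoints. Starting from this observation,
Gutkin and Schroeder showed that compact flat manifolds are uniformly secure.
Their main theorem says that no other compact locally symmetric space is secure
\cite{GS}. Burns and Gutkin \cite{BuG} and Lafont and Schmidt \cite{LS} then
conjectured that local symmetry is irrelevant here: {\em every secure compact
Riemannian manifold is flat.}

Several cases of the conjecture are known. By counting geodesics, the papers
\cite{BuG,LS} prove it for nonpositive curvature. They also show that a compact
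manifold with no conjugate points and positive topological entropy has no secure
configurations. A uniformly secure compact manifold has zero entropy and a
virtually nilpotent fundamental group, and it is flat if it has no conjugate
points \cite{BuG}. Flatness also follows if the blocking sets satisfy continuity
and separation conditions \cite{LS}. Using minimal geodesics, Bangert and Gutkin
\cite{BaG} proved the conjecture for surfaces of positive genus; see also the
independent work of Ho \cite{Ho}. Gerber and Ku \cite{GK} showed that a generic
metric is insecure, and Gerber and Liu \cite{GL} found analytic metrics on $S^2$
with no secure configurations. To our knowledge, the conjecture has remained open
for $S^2$ and for the tori $T^n$, $n\ge3$, even assuming uniform security.

\medskip

We prove the conjecture in all dimensions, with compactness relaxed to
finiteness of volume. Our results are as follows.

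\medskip

\noindent 1. A manifold of finite volume is secure iff it is flat. See
Theorem~\ref{main_thm}. In particular, for these manifolds security and uniform
security are equivalent. See Corollary~\ref{main_cor}.

\noindent 2. Let $M$ be a nonflat manifold of finite volume. Then either the
insecure configurations form a set of the second category in $M\times M$, or some
two points of $M$ are joined by uncountably many geodesics. See
Theorem~\ref{flat_thm}. Neither alternative can be omitted.

\medskip

In Section~\ref{prelim} we attach to every geodesic a space $N$ of Jacobi fields,
which records how nearby orbits of the geodesic flow return, and we outline the
proof. In Section~\ref{block} we show that blocking points may be assumed to
depend smoothly on the configuration, and we differentiate the blocking
condition. In Section~\ref{parallel} we deduce that the fields in $N$ are
parallel. Section~\ref{finite} combines this with Poincar\'e recurrence. From the
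literature on security we use only Proposition~\ref{flat_prop} and
Lemma~\ref{LS_lem} below.

\section{Preliminaries} \label{prelim}

\subsection{Jacobi fields} \label{jacobi_sub}
Let $\pi:SM\to M$ be the unit tangent bundle, $\phi_t$ the geodesic flow, $X$ its
generator, and $\ga_v(t)=\pi\phi_tv$. Let $\cJ(v)$ be the space of normal Jacobi
fields along $\ga_v$. We use the standard identification
$T_vSM=\R X\oplus\cJ(v)$, in which $J\in\cJ(v)$ has horizontal part $J(0)$ and
vertical part $J'(0)$. The spaces $\cJ(v)$ and $\cJ(\phi_tv)$ consist of fields
along the same geodesic, and in these terms the differential of $\phi_t$ is the
identity. The expression
$$
\om(Y,J)=\ip{Y(r)}{J'(r)}-\ip{Y'(r)}{J(r)}
$$
does not depend on $r$. Suppose that $J\in\cJ(v)$ and $r\in\R$ depend on a
parameter $\sigma$, and that $J(r)=0$ for all $\sigma$. Then
$(\partial_\sigma J)(r)=-(\partial_\sigma r)J'(r)$. Hence
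\begin{equation} \label{moving_eq}
\om(Y,\partial_\sigma J)=(\partial_\sigma r)\ip{Y'(r)}{J'(r)}
\qquad\text{whenever } Y(r)=0.
\end{equation}

We regard $(v,t)\in SM\times\R$ as a {\em segment}, with endpoints $\pi v$,
$\ga_v(t)$ and {\em end vectors} $(v,\phi_tv)$. It is {\em nondegenerate} if the
endpoint map $SM\times\R\to M\times M$ is a local diffeomorphism at $(v,t)$. This
means that $t\ne0$ and the endpoints are not conjugate along the segment.
Nondegenerate segments form an open, dense set.

\subsection{Security and the exponential map} \label{exp_sub}
The easy half of the conjecture is Proposition~2 of \cite{GS}.

\begin{prop}[Gutkin, Schroeder] \label{flat_prop}
A compact flat manifold is uniformly secure. The number of blocking points needed
is bounded in terms of its dimension.
\end{prop}

The next statement is Proposition~2.1 of \cite{LS}, where $M$ is assumed compact.
We recall the argument, which does not need this assumption.

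\begin{lem}[Lafont, Schmidt] \label{LS_lem}
If $M$ is secure, then $\exp_x^{-1}(y)$ is discrete for all $x,y\in M$.
\end{lem}

\begin{proof}
Call $\eta\in T_xM$ bad if it is not isolated in its fibre under $\exp_x$. Bad
vectors are critical points of $\exp_x$, and a bounded part of a ray contains
finitely many of these. So if the claim fails, there is a bad $\eta\ne0$ such
that no $t\eta$ with $0<t<1$ is bad. Set $y=\exp_x\eta$, and let
$\eta_i\to\eta$ with $\eta_i\ne\eta$ and $\exp_x\eta_i=y$. For large $i$ the
vector $\eta_i$ is not proportional to $\eta$. Each segment $\exp_x(t\eta_i)$,
$0\le t\le1$, contains a connecting geodesic. Passing to a subsequence, we find a
point $z\ne x,y$ and times $t_i\to t$ with $\exp_x(t_i\eta_i)=z$. Then $0<t<1$
and $t\eta$ is bad, a contradiction.
\end{proof}

Thus a secure manifold has the following two properties. They are all that we
will use.
\begin{itemize}
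\item[(G)] The secure configurations form a residual subset of $M\times M$.
\item[(C)] For all $x,y\in M$ the set $\exp_x^{-1}(y)$ is at most countable.
\end{itemize}

\subsection{The orbit relation} \label{orbit_sub}
We need the smooth version of the Zariski tangent space. Let $Y$ be any subset of
a manifold, and let $P\in Y$. Then $T_PY$ is the intersection of the kernels of
$df(P)$, taken over all smooth functions $f$ that are defined near $P$ and vanish
on $Y$. Choose such functions whose differentials form a basis of the annihilator
of $T_PY$. Their common zero set is, near $P$, a submanifold of dimension
$\dim T_PY$ that contains $Y$. Therefore $\dim T_PY$ is upper semicontinuous on
$Y$. If a smooth map sends $P$, and a dense subset of a neighborhood of $P$ in
$Y$, into a set $Y'$, then its differential sends $T_PY$ into the tangent space
of $Y'$.

We apply this to the {\em orbit relation}
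$$
\cR=\{(v,\phi_tv):v\in SM,\ t\in\R\}\subset SM\times SM.
$$
We write points of $SM\times SM$ as $P=(p,q)$, and set
$e(P)=(x,y)=(\pi p,\pi q)$. The set $\cR$ contains the diagonal, and is invariant
under the flows of $X_1=(X,0)$ and $X_2=(0,X)$.

\begin{defin} \label{N_def}
For $v\in SM$ set
$$
N(v)=\{K\in\cJ(v):(0,K)\in T_{(v,v)}\cR\},\qquad d(v)=\dim N(v).
$$
\end{defin}

By invariance, $N=N(v)$ depends only on the geodesic $\ga=\ga_v$. It does not
depend on the orientation of $\ga$, since $(p,q)\mapsto(-p,-q)$ preserves $\cR$.
At $P=(\dot\ga(s),\dot\ga(t))$ we have
\begin{equation} \label{tangent_eq}
T_P\cR=\R X_1\oplus\R X_2\oplus\{(J_1,J_2):J_2-J_1\in N\}.
\end{equation}
This space has dimension $2n+d(v)$. Let $\Om\subset SM$ be the set of vectors
near which $d$ is constant. It is open and invariant under the flow. It is dense,
because $d$ is upper semicontinuous and takes finitely many values.

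Let $P=(p,q)\in\cR$ with $p\in\Om$. Then there are a neighborhood $\cO$ of $P$,
on which $d(p)=d(q)=d$ is constant, and a submanifold $Z\subset\cO$ of dimension
$2n+d$ that contains $\cR\cap\cO$. We construct $Z$ first in a product of two
transversals to the flow, and then let it flow. In this way we make $X_1$ and
$X_2$ tangent to $Z$. We call such a $Z$ a {\em hull} at $P$, of {\em rank} $d$.
By the dimension count,
\begin{equation} \label{hull_eq}
T_{P'}Z=T_{P'}\cR\qquad\text{for all } P'\in\cR\cap Z.
\end{equation}
Applied along the diagonal, this shows that $N$ is a smooth bundle over $\Om$. An
open subset of a hull that meets $\cR$ is again a hull.

The set $\cR$ need not be dense in $Z$. Nevertheless, identities valid on $\cR$
can be differentiated along $Z$.

\begin{lem} \label{diff_lem}
A smooth function on a hull $Z$ that vanishes on a dense subset of $\cR\cap Z$
vanishes to infinite order at every point of $\cR\cap Z$.
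\end{lem}

\begin{proof}
The function vanishes on $\cR\cap Z$. By eq.~\eqref{hull_eq}, so does its
derivative along any vector field on $Z$. Now iterate.
\end{proof}

Let $P=(\dot\ga(s),\dot\ga(t))\in Z$ come from a nondegenerate segment. By
eq.~\eqref{tangent_eq}, the map $e:Z\to M\times M$ is a submersion near $P$. Let
$V$ be the tangent bundle of its fibres. At $P$,
\begin{equation} \label{V_eq}
V=\{(J_1,J_2):J_2-J_1\in N,\ J_1(s)=0,\ J_2(t)=0\},
\end{equation}
and $(J_1,J_2)\mapsto J_2-J_1$ is an isomorphism $V\to N$. Along a fibre of $e$
the vectors $p$ and $q$ vary in the fixed spaces $T_xM$ and $T_yM$. For
$\xi\in V$ we denote their derivatives by
$$
a(\xi)=\xi p,\qquad b(\xi)=\xi q.
$$
At $P$ we have $a(\xi)=J_1'(s)$ and $b(\xi)=J_2'(t)$. Set
$$
g_1(\xi,\eta)=\ip{a(\xi)}{a(\eta)},\qquad g_2(\xi,\eta)=\ip{b(\xi)}{b(\eta)}.
$$
Finally, let $\cE(P)\subset T_xM$ be the span of the derivatives at $P$, of all
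positive orders, of $p$ along the fibre of $e$. Set
$$
\de(P)=\dist(p,\cE(P))\in[0,1].
$$
Locally $\de$ is an infimum of continuous functions, so it is upper
semicontinuous on the part of $Z$ where $e$ is a submersion.

\subsection{Secure manifolds are flat: Outline of the proof} \label{outline_sub}
On a flat torus $N$ consists of all parallel normal fields, and on a round sphere
$N=0$. The main step is to show that under (G) and (C) the fields in $N$ are
always parallel.

By a Baire category argument, a dense set of points of $\cR$ comes from segments
blocked by a point $z(x,y)$ that depends smoothly on the endpoints.
Lemma~\ref{diff_lem} lets us differentiate this condition. We have no control
over the length of these segments, or over the position of $z$. However, the
resulting relations can be tested against quantities that are continuous on a
hull. Approximating the end vectors of a very short segment by the end vectors of
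blocked segments, we compute these quantities from the Taylor expansion of the
Jacobi equation. This shows first that the fields in $N$ have constant length,
and then that they are parallel.

Once this is known, we can steer a recurrent geodesic, in the directions given by
$N$, until it returns exactly to its starting point. The loop so obtained belongs
to a family of loops of dimension $n-1-d$. By (C), $d=n-1$, and the curvature
vanishes.

\section{Blocking points as functions of the configuration} \label{block}

In this section and the next we assume that $M$ satisfies (G) and (C).

\subsection{Smooth blocking maps} \label{smooth_sub}
A {\em blocking map} is a smooth map $z:U\to M$, where $U\subset M\times M$ is
open and $z(x,y)\notin\{x,y\}$. We denote its partial differentials by
$$
A:T_xM\to T_zM,\qquad B:T_yM\to T_zM.
$$
We say that $z$ {\em stably blocks} a nondegenerate segment if
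$z(\pi v,\ga_v(t))=\ga_v(\tau)$ for all nearby segments $(v,t)$, where $\tau$ is
a smooth function of $(v,t)$. Sliding the endpoints along a fixed geodesic $\ga$,
we then have $z(\ga(s),\ga(t))=\ga(\tau(s,t))$. Therefore
\begin{equation} \label{collinear_eq}
Ap=\al u,\qquad Bq=\be u,
\end{equation}
where $p=\dot\ga(s)$, $q=\dot\ga(t)$, $u=\dot\ga(\tau)$, $\al=\partial_s\tau$,
and $\be=\partial_t\tau$.

\begin{defin} \label{chart_def}
A {\em blocking chart} consists of a hull $Z$ of positive rank, a blocking map
$z$ defined near $e(Z)$ with $A$ and $B$ invertible, and a sign, subject to the
following condition. Call $P\in Z$ {\em blocked} if it is the pair of end vectors
of a segment that is stably blocked by $z$, with $\al$ of the given sign. Then
the blocked points are dense in $\cR\cap Z$.
\end{defin}

\begin{prop} \label{chart_prop}
Every hull of positive rank has an open subset that carries a blocking chart.
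\end{prop}

\begin{proof}
{\em Step 1: A countable supply of blocking maps.}
Cover the set of nondegenerate segments by countably many open sets on which the
endpoint map is injective. This gives countably many families of segments
$\ga_i(x,y;\cdot)$, each depending smoothly on its endpoints. For each family we
take the midpoint, as a function of $(x,y)$.

Suppose that $\ga_i(x_0,y_0;r_0)=\ga_k(x_0,y_0;r_0')$, and that the two
velocities are linearly independent. We allow $i=k$. Then $(r_0,r_0')$ is a
nondegenerate critical point of the squared distance between
$\ga_i(x_0,y_0;r)$ and $\ga_k(x_0,y_0;r')$. In a neighborhood of
$(x_0,y_0,r_0,r_0')$ the critical points of this function form a smooth graph
$r=r(x,y)$, $r'=r'(x,y)$, and every crossing in the neighborhood lies on the
graph. We take the map $\ga_i(x,y;r(x,y))$. Countably many such neighborhoods
cover all the crossings. Restricting each of the chosen maps to the open set
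where its value differs from $x$ and $y$, we obtain blocking maps
$z_1,z_2,\dots$.

Let $(x,y)$ be secure and a regular value of the endpoint map; then $x\ne y$. By
(G) and Sard's theorem, such pairs form a residual set. Consider a point of a
finite blocking set. If the connecting geodesics pass through it in two
independent directions, it equals $z_j(x,y)$ for some $j$. Otherwise at most two
connecting geodesics pass through it, since such a geodesic is determined by any
one of its interior tangent vectors. We then replace the point by their
midpoints. Every segment from $x$ to $y$ contains a connecting geodesic. Hence,
for some finite set $F$ of indices, $(x,y)$ belongs to the set $W_F$ of pairs
with the following property: the points $z_j(x,y)$, $j\in F$, are defined, and
every nondegenerate segment from $x$ to $y$ contains one of them.

{\em Step 2: Stable blocking.}
A nondegenerate segment that avoids these points persists, and still avoids them,
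when $(x,y)$ is perturbed. Thus $W_F$ is closed in the common domain of the maps
$z_j$, $j\in F$. By Baire's theorem, the union of the interiors of the sets $W_F$
is dense in $M\times M$. Let $Z$ be the given hull. The set $e(\cR\cap Z)$ has
interior points. So we can shrink $Z$ until $e(Z)$ lies in an open set
$U\subset W_F$ on which the partial differentials of each $z_j$, $j\in F$, have
constant rank.

Let $(v_0,t_0)$ be a nondegenerate segment with endpoints in $U$. It meets the
points $z_j$, $j\in F$, at finitely many times. For each such $j$ and each such
time $\tau_0$, let $\tau(v,t)$ be the time near $\tau_0$ at which $\ga_v$ is
closest to $z_j(\pi v,\ga_v(t))$. This is a smooth function near $(v_0,t_0)$. A
nearby segment can meet the points $z_j$ only at these times. Hence a
neighborhood of $(v_0,t_0)$ is covered by finitely many closed sets of the form
$$
\{(v,t):\ga_v(\tau(v,t))=z_j(\pi v,\ga_v(t))\},
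$$
and the union of their interiors is dense in it. So the end vectors of segments
stably blocked by some $z_j$, $j\in F$, are dense in $\cR\cap Z$. Since $F$ is
finite, after shrinking $Z$ the same holds for a single map $z=z_j$.

{\em Step 3: Invertibility.}
Suppose that $B$ is not invertible. Shrinking $U$ and $Z$, we choose a smooth
nonvanishing section $\eta(x,y)$ of $\ker B$. Consider a stably blocked segment
with end vectors $(p,q)\in Z$. Keep $x$ fixed, and move $y$ along the integral
curve of $\eta$. The point $z\ne x$ does not move, and the varying segment keeps
passing through it. If $\eta$ were not parallel to $q$, the initial direction
would vary, contrary to (C). Thus $q\wedge\eta=0$ on a dense subset of
$\cR\cap Z$.

By Lemma~\ref{diff_lem}, $b=0$ at the end vectors of every stably blocked
segment. In eq.~\eqref{V_eq} this means that $J_2=0$, so every $K\in N$ vanishes
at $s$. The same holds for all nearby $s$. Hence $N=0$, whereas the rank is
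positive. This shows that $B$ is invertible. The same argument, with $x$ and $y$
interchanged, applies to $A$.

By eq.~\eqref{collinear_eq}, we now have $\al\ne0$. After a last shrinking, the
segments with one of the two signs of $\al$ give a dense subset of $\cR\cap Z$.
\end{proof}

\subsection{The linearized blocking condition} \label{linear_sub}
Fix a blocking chart.\footnote{The level sets of $x$, $y$ and $z$ form a
three-web on $U$, and eq.~\eqref{collinear_eq} is akin to the condition defining
transversally geodesic surfaces of a web \cite{AS}. We use no results of that
theory.} Using its sign, set
$$
\al=\pm|Ap|,\qquad u=Ap/\al,\qquad \be=\ip{Bq}{u}.
$$
These are smooth on $Z$, and at blocked points they agree with the quantities in
eq.~\eqref{collinear_eq}. In particular, $Bq=\be u$ and $\be\ne0$ at blocked
points. Along a fibre of $e$ the vector $u$ varies in the fixed space $T_zM$. For
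$\xi,\eta\in V$ set $c(\xi)=\xi u$ and $g_3(\xi,\eta)=\ip{c(\xi)}{c(\eta)}$.

\begin{lem} \label{linear_lem}
Consider the blocked points $(\dot\ga(s),\dot\ga(t))$ obtained by sliding
slightly the endpoints of a blocked segment of a geodesic $\ga$. There is a
linear map $\La:N\to N$, independent of $(s,t)$, with the following properties.
(We let $\La$ act on $V$ through the isomorphism $V\to N$.)

\noindent 1. Let $J_2-J_1\in N$, and set $J_3=J_2-\La(J_2-J_1)$. Then
\begin{equation} \label{J3_eq}
J_3(\tau)\equiv AJ_1(s)+BJ_2(t)\pmod{\R u}.
\end{equation}
If $\xi=(J_1,J_2)\in V$, then $J_3(\tau)=0$ and $J_3'(\tau)=c(\xi)$.

\noindent 2. For $\xi\in V$ we have
\begin{align}
Aa(\xi)&=\al c(\xi)+(\xi\al)u, & Bb(\xi)&=\be c(\xi)+(\xi\be)u,
\label{direct_eq}\\
A^*c(\xi)&=a(\La\xi), & B^*c(\xi)&=b((1-\La)\xi). \label{adjoint_eq}
\end{align}

\noindent 3. The forms $g_1,g_2,g_3$ are positive definite, and
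\begin{equation} \label{forms_eq}
g_1(\La\xi,\eta)=\al g_3(\xi,\eta),\qquad
g_2((1-\La)\xi,\eta)=\be g_3(\xi,\eta).
\end{equation}
In particular, $\La$ and $1-\La$ are invertible.

\noindent 4. No nonzero $K\in N$ vanishes at $t$.
\end{lem}

\begin{proof}
Let $J_3$ be the image of $(J_1,J_2)\in TZ$ under the differential of
$u:Z\to SM$, taken modulo $X$. The map $(p,q)\mapsto(p,u)$ sends blocked points
into $\cR$. By eq.~\eqref{tangent_eq}, $J_3-J_1\in N$. A vector $(J,J)$ is
realized by a variation of the segment, and the blocking is stable, so in this
case $J_3=J$. Hence $J_3=J_2-\La(J_2-J_1)$ for a linear map $\La:N\to N$.

Let $f$ be a function on a flow box about $u$ with $Xf=0$. The functions
$X_1(f\circ u)$ and $X_2(f\circ u)$ vanish at blocked points. By
Lemma~\ref{diff_lem}, so do their differentials. These differentials are the Lie
derivatives of $d(f\circ u)$ along $X_1$ and $X_2$. Therefore, for fixed
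$(J_1,J_2)$, the number $df(J_3)$ does not depend on $(s,t)$. As $f$ is
arbitrary, neither does $\La$. Differentiating $\pi u=z(x,y)$, we obtain the rest
of claim 1.

Eq.~\eqref{direct_eq} is the derivative of eq.~\eqref{collinear_eq}, which we may
take by Lemma~\ref{diff_lem}. To prove eq.~\eqref{adjoint_eq}, write
$\xi=(J_1^\xi,J_2^\xi)$. Then $J_3=J_1^{\La\xi}+J_2^{(1-\La)\xi}$. So for any
normal Jacobi field $Y$,
$$
\om(Y,J_3)=\ip{Y(s)}{a(\La\xi)}+\ip{Y(t)}{b((1-\La)\xi)}.
$$
On the other hand, eq.~\eqref{J3_eq} for the pair $(Y,Y)$ gives
$$
\om(Y,J_3)=\ip{Y(\tau)}{c(\xi)}=\ip{Y(s)}{A^*c(\xi)}+\ip{Y(t)}{B^*c(\xi)}.
$$
The segment is nondegenerate, so $Y(s)\perp p$ and $Y(t)\perp q$ are arbitrary.
Also $A^*c(\xi)\perp p$ and $B^*c(\xi)\perp q$, by eq.~\eqref{collinear_eq}. This
proves claim 2.

The vectors $a(\xi),b(\xi),c(\xi)$ are orthogonal to $p,q,u$ respectively. By
eqs.~\eqref{collinear_eq} and~\eqref{direct_eq}, if one of them vanishes, then
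all three do, and then $\xi=0$. Thus the forms $g_i$ are positive definite.
Further,
$$
g_1(\La\xi,\eta)=\ip{c(\xi)}{Aa(\eta)}=\al g_3(\xi,\eta),
$$
and likewise for $g_2$. Finally, if $K\in N$ and $K(t)=0$, then $\xi=(0,K)$
belongs to $V$ and $a(\xi)=0$. Hence $K=0$.
\end{proof}

By eq.~\eqref{forms_eq}, $V$ has a basis of eigenvectors of $\La$ that is
orthogonal for all three forms. On an eigenvector with eigenvalue $\la$, the
ratios of the quadratic forms are
\begin{equation} \label{ratio_eq}
\frac{g_3}{g_1}=\frac{\la}{\al},\qquad
\frac{g_2}{g_1}=\frac{\be\la}{\al(1-\la)}.
\end{equation}

\subsection{Higher derivatives and two inequalities} \label{higher_sub}
We now use the full strength of Lemma~\ref{diff_lem}. The next lemma will show
that $\al$ and $\be$ are stationary along the fibres of $e$.

\begin{lem} \label{series_lem}
Let $S_1,S_2$ be positive definite symmetric operators on a Euclidean space. Let
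$u$ be a formal power series in one variable with coefficients in this space, and
let $\al,\be,\la$ be real formal power series. Suppose that
$u',\al,\be,\la,1-\la$ have nonzero constant terms, and that
$$
|u|^2=\be^2\ip{S_2^{-1}u}{u}=1,\qquad
S_1u'=\la(\al u)',\qquad S_2u'=(1-\la)(\be u)'.
$$
Then $\al'(0)=\be'(0)=0$.
\end{lem}

\begin{proof}
We have $\ip{u}{u'}=0$ and $\ip{u}{u''}=-|u'|^2$. Therefore
\begin{align*}
\ip{S_1u''}{u'}&=(\la'\al+2\la\al')|u'|^2+\la\al\ip{u'}{u''},\\
\ip{S_1u'}{u''}&=-\la\al'|u'|^2+\la\al\ip{u'}{u''}.
\end{align*}
As $S_1$ is symmetric, $\la'\al+3\la\al'=0$. The same computation applies to
$S_2$. Thus
$$
\la=C_1\al^{-3},\qquad 1-\la=C_2\be^{-3}
$$
with nonzero constants $C_1,C_2$, and it suffices to prove that $\al'(0)=0$.

Suppose not. Set $\vartheta=\la\al=C_1\al^{-2}$. Then $\vartheta'=-2\la\al'$ has
a nonzero constant term, and we can use $\vartheta-\vartheta(0)$ as the formal
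variable. The equation for $S_1u'$ becomes
$$
2(\vartheta-S_1)\,\frac{du}{d\vartheta}=u.
$$
Let $\sigma_i>0$ be the eigenvalues of $S_1$. The component of $u$ in the $i$-th
eigenspace is zero if $\sigma_i=\vartheta(0)$. Otherwise it is a constant complex
vector times a branch of $\sqrt{\vartheta-\sigma_i}$. So all of our series
converge, and $\be^{-2}=\ip{S_2^{-1}u}{u}$ is a polynomial in these square roots.

Now $\la$ is a nonzero constant multiple of $\vartheta^{3/2}$, and
$2\la=1+\la^2-C_2^2\be^{-6}$. Hence $\vartheta^{3/2}$ is a polynomial in
$\vartheta$ and the roots $\sqrt{\vartheta-\sigma_i}$. Continue this identity
analytically along a loop that has winding number one about $0$, and zero about
every $\sigma_i$. One side changes sign and the other does not. This is a
contradiction.
\end{proof}

Let $Z$ be a hull. We call $P\in Z$ {\em good} if it is a blocked point of a
blocking chart carried by an open subset of $Z$, and
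\begin{equation} \label{good_eq}
(1-\de(P)^2)\min\frac{g_2}{g_1}\le1,\qquad
(1-\de(P)^2)\min\frac{g_3}{g_1}\le1.
\end{equation}
The minima are taken over the nonzero vectors of $V$ at $P$.

\begin{prop} \label{good_prop}
If $Z$ is a hull of positive rank, then the good points are dense in
$\cR\cap Z$.
\end{prop}

\begin{proof}
By Proposition~\ref{chart_prop}, it suffices to find one good point in a given
blocking chart. We shrink the chart about a blocked point, so that $e$ is a
submersion, $g_1$ is positive definite, and $\be\ne0$. The first formula in
eq.~\eqref{forms_eq} then defines a smooth $g_1$-symmetric endomorphism $\La$ of
$V$ over the whole chart.

Among the blocked points choose one, $P$, at which $\La$ has the largest number
of distinct eigenvalues. Near $P$, the bundle $V$ splits smoothly into the
spectral subbundles that extend the eigenspaces at $P$. By maximality, $\La$ is
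scalar on each of them at every blocked point near $P$. So near $P$ there are a
smooth frame $\xi_1,\dots,\xi_d$ of $V$ and smooth functions $\la_k$ such that
$\La\xi_k=\la_k\xi_k$ at blocked points.

By eqs.~\eqref{collinear_eq}, \eqref{direct_eq} and~\eqref{adjoint_eq}, at these
points $\be^2\ip{(BB^*)^{-1}u}{u}=1$, and
$$
AA^*\,\xi_ku=\la_k\,\xi_k(\al u),\qquad
BB^*\,\xi_ku=(1-\la_k)\,\xi_k(\be u).
$$
By Lemma~\ref{diff_lem}, these identities hold there to infinite order. The
operators $A$ and $B$ are constant along the integral curves of $\xi_k$. Applying
Lemma~\ref{series_lem} to the Taylor series along such a curve, we get
$\xi_k\al=\xi_k\be=0$ at all blocked points near $P$.

Let $L$ be either $A$ or $B^{-1}A$. By eqs.~\eqref{direct_eq}
and~\eqref{adjoint_eq}, at blocked points near $P$ we now have
\begin{equation} \label{eigen_eq}
L^*L\,\xi_kp=\sigma_k\,\xi_kp,
\end{equation}
where $\sigma_k=\al\la_k$ in the first case, and
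$\sigma_k=\al\la_k/(\be(1-\la_k))$ in the second. Again this holds to infinite
order. On the fibre of $e$ through $P$ the operator $L^*L$ is constant. Let $\Pi$
be the orthogonal projection onto the sum of its eigenspaces whose eigenvalues
are not among the numbers $\sigma_k(P)$. Near $P$ the operator $L^*L-\sigma_k$ is
invertible on the image of $\Pi$. By eq.~\eqref{eigen_eq}, each $\Pi\,\xi_kp$
vanishes to infinite order at $P$ along the fibre. Thus $\Pi\,\cE(P)=0$, and so
$|\Pi p|\le\de(P)$. It follows that at $P$
$$
|Lp|^2\ge(1-\de(P)^2)\min_k\sigma_k.
$$
The left side equals $\al^2$ in the first case and $\al^2/\be^2$ in the second.
In view of eq.~\eqref{ratio_eq}, this is eq.~\eqref{good_eq}.
\end{proof}

\section{Parallel Jacobi fields} \label{parallel}

This section is devoted to the following statement, which needs no assumption on
the volume.

\begin{thm} \label{parallel_thm}
Let $M$ satisfy {\em (G)} and {\em (C)}. Then for every $v\in\Om$ all fields in
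$N(v)$ are parallel along $\ga_v$.
\end{thm}

\subsection{Short segments} \label{short_sub}
Let $v\in\Om$ be such that $K\mapsto K(0)$ is injective on $N(v)$. This is an
open condition. For $p$ near $v$ set
$$
E(p)=\R p\oplus\{K(0):K\in N(p)\}\subset T_{\pi p}M.
$$
Let $Z$ be a hull at $(v,v)$, let $x=\pi v$, and let $Z^x\subset Z$ be the
submanifold on which $\pi p=x$. For $(p,q)\in Z^x$ near $(v,v)$, let
$\zeta\in E(p)$ be the orthogonal projection of the short vector
$\exp_x^{-1}(\pi q)$. By eqs.~\eqref{tangent_eq} and~\eqref{hull_eq},
$(p,\zeta)$ are coordinates on $Z^x$ near $(v,v)$, and
\begin{equation} \label{coord_eq}
\exp_x^{-1}(\pi q)=\Psi(p,\zeta)=\zeta+O(|\zeta|^2),\qquad \Psi(p,hp)=hp.
\end{equation}
The diagonal $q=p$ is given by $\zeta=0$.

Let $\Om_+\subset\Om$ be the set where $d>0$. Let $\Om'\subset\Om_+$ be the open
subset where $K\mapsto K(0)$ is injective. By Proposition~\ref{chart_prop} and
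claim 4 of Lemma~\ref{linear_lem}, $\Om'$ is dense in $\Om_+$.

Let $v\in\Om'$ and $\ga=\ga_v$. For small $h>0$ the point $P_h=(v,\phi_hv)$
belongs to $Z$. More generally, consider $(\dot\ga(s),\dot\ga(t))$ with $s,t$
small and $h=t-s\ne0$. We work in a parallel frame along $\ga$. In expansions on
short segments, $O(h^j)$ stands for $h^j$ times a function of $(s,t)$ that is
smooth across $s=t$. Such expansions may be differentiated.

Choose a basis of $N$, and let $\bK(r)$ be the matrix whose columns are the basis
fields at time $r$. We parametrize $V$ by $k\in\R^d$, setting $J_1-J_2=h\bK k$.
Then $J_1(t)=h\bK(t)k$ and $J_2(s)=-h\bK(s)k$. A Jacobi field vanishing at $s$
satisfies $J(t)=h(\Id+O(h^2))J'(s)$, and similarly with $s$ and $t$ interchanged.
Hence
\begin{equation} \label{short_eq}
a=(\bK(t)+O(h^2))k,\qquad b=(\bK(s)+O(h^2))k.
\end{equation}

So, for small $h$, the forms $g_1,g_2$ are positive definite on a neighborhood of
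$P_h$ in $Z$. There we define $\rho_1:N(p)\to V$ and $\rho_2:N(q)\to V$ by
$$
g_1(\rho_1K,\xi)=\ip{K|_x}{a(\xi)},\qquad
g_2(\rho_2K,\xi)=\ip{K|_y}{b(\xi)}.
$$
Here $K|_x$ and $K|_y$ are the initial values of fields in $N(p)$ and $N(q)$. By
eq.~\eqref{short_eq}, both maps are invertible near $P_h$. Set
$$
\Theta=\rho_2^{-1}\rho_1:N(p)\to N(q).
$$
We write $\partial_s,\partial_t$, or subscripts, for the derivatives along
$X_1,X_2$. The bundle $N$ is canonically trivial along short orbit segments.
Therefore $\Theta^{-1}\partial_s\Theta$ and $\Theta^{-1}\partial_t\Theta$ are
well defined and continuous on $Z$ near $P_h$. Their definition does not refer to
a geodesic leading from $p$ to $q$.

We compute $\Theta$ in two situations. On the short segments of $\ga$, by
eq.~\eqref{short_eq}, it extends smoothly across $s=t$, where it is the identity.
Take the basis of $N$ orthonormal at time $0$, and set $H=\bK(0)^*\bK'(0)$. At
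$P_h$ we get $\rho_1=\Id-hH+O(h^2)$ and $\rho_2=\Id+hH+O(h^2)$. Thus
\begin{equation} \label{theta_short_eq}
\Theta^{-1}\partial_t\Theta=-2H+O(h),\qquad
\Theta^{-1}\partial_s\Theta=O(1)\qquad\text{at } P_h.
\end{equation}

Next, consider a blocked point near $P_h$, and use the notation of
Lemma~\ref{linear_lem} for its geodesic. By eq.~\eqref{J3_eq}, for $K\in N$ we
have $AK(s)\equiv(\La K)(\tau)$ and $BK(t)\equiv((1-\La)K)(\tau)$ modulo $u$.
Pairing with $c(\xi)$, and using eqs.~\eqref{adjoint_eq} and~\eqref{forms_eq}, we
find
\begin{align*}
\ip{(\La K)(\tau)}{c(\xi)}&=\al g_3(\rho_1K,\xi),\\
\ip{((1-\La)K)(\tau)}{c(\xi)}&=\be g_3(\rho_2K,\xi).
\end{align*}
Hence $\al\rho_1(1-\La)=\be\rho_2\La$. Set $m=\al/\be$. Then
$\Theta=m^{-1}\La(1-\La)^{-1}$. Since $\La$ does not depend on $(s,t)$, at
blocked points
\begin{equation} \label{theta_block_eq}
\Theta^{-1}\partial_s\Theta=-\frac{m_s}{m}\Id,\qquad
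\Theta^{-1}\partial_t\Theta=-\frac{m_t}{m}\Id.
\end{equation}

\subsection{Proof of parallelism} \label{proof_sub}
Theorem~\ref{parallel_thm} rests on two lemmas, whose proofs we postpone to
section~\ref{lemmas_sub}.

\begin{lem} \label{osc_lem}
There is a dense set $\Om''\subset\Om'$ such that for each $v\in\Om''$ we have
$\de(P_h)=O(h)$ as $h\to0$.
\end{lem}

\begin{lem} \label{orth_lem}
For $v\in\Om_+$ and $K,\tilde K\in N(v)$ we have $\ip{\tilde K}{K'}=0$ along
$\ga_v$. Consequently, $\ip{\tilde K}{K}$ is constant along $\ga_v$, and $\om$
vanishes on $N(v)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{parallel_thm}]
By continuity and invariance under the flow, it suffices to show that $K'(0)=0$
for $v\in\Om''$ and $K\in N(v)$ with $|K|=1$. Suppose that
$\kappa=|K'(0)|^2>0$.

{\em Step 1: Estimates on short segments.}
For $(p,q)\in Z$ near $P_h$ and $K\in N(p)$ there is a unique $\xi\in V$ such
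that
\begin{equation} \label{xi_eq}
\ip{\tilde K|_x}{a(\xi)}=\ip{\tilde K}{K}\qquad\text{for all }\tilde K\in N(p).
\end{equation}
It depends smoothly on $(p,q,K)$. Write $a=a(\xi)$ and $b=b(\xi)$. Keeping $K$
fixed, we form the derivatives $a_t\in T_xM$ and $b_s\in T_yM$, the function
$\psi=-\ip{a}{a_t}$, and its derivatives $\psi_s,\psi_t$. All of them are
continuous in $(p,q,K)$.

On the short segments of $\ga_v$, take an orthonormal basis of $N$. By
Lemma~\ref{orth_lem}, $\bK(s)^*\bK(t)=\Id+O(h^2)$. So eq.~\eqref{short_eq} gives
$a=K(t)+O(h^2)$ and $b=K(s)+O(h^2)$. By eq.~\eqref{xi_eq}, $a-K(s)$ is orthogonal
to $K(s)$, whence $|a|^2=1+h^2|K'(s)|^2+O(h^3)$. Therefore at $P_h$ we have
\begin{equation} \label{est_eq}
\begin{gathered}
|a_t|^2,\ |b_s|^2,\ \psi_s,\ -\psi_t=\kappa+O(h),\qquad
\psi=-\kappa h+O(h^2),\\
|a|^2=1+O(h^2),\qquad g_2/g_1=1+O(h^2),\qquad \de=O(h),\\
\Theta^{-1}\partial_s\Theta,\ \Theta^{-1}\partial_t\Theta=O(1).
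\end{gathered}
\end{equation}

From now on $O(\cdot)$ denotes a bound with a constant independent of $h$. The
function $\de$ is upper semicontinuous, and the other quantities in
eq.~\eqref{est_eq} are continuous. By Proposition~\ref{good_prop}, for each small
$h$ there are a good point $P=(p,q)$ near $P_h$ and a unit field $K\in N(p)$ for
which eq.~\eqref{est_eq} still holds. For the rest of the proof we work on the
geodesic of the blocked segment that defines $P$. This segment may be very long;
$h$ is only a parameter in the estimates.

{\em Step 2: Three identities at $P$.}
Let $(s,t)$ vary near the times of the endpoints. Write $\xi=(J_1,J_2)$, and let
$J_3$ be as in Lemma~\ref{linear_lem}. These are three Jacobi fields depending on
$(s,t)$. They vanish at $s,t,\tau$, with derivatives $a,b,c=c(\xi)$ respectively,
and they differ by elements of $N$. Since $\om$ vanishes on $N$,
eq.~\eqref{xi_eq} gives
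\begin{equation} \label{moment_eq}
\om(\tilde K,J_i)=\ip{\tilde K}{K}\qquad(\tilde K\in N,\ i=1,2,3).
\end{equation}
The right side is constant. So all partial derivatives of $J_i$ of positive order
with respect to $(s,t)$ are $\om$-orthogonal to $N$. Hence the value of $\om$ on
two such derivatives does not depend on $i$, and we omit the index.

We apply eq.~\eqref{moving_eq} to the families $J_1$ and $\partial_tJ_1$, which
vanish at $s$, and to $\partial_sJ_2$, which vanishes at $t$. This yields
$\om(J_s,J_t)=\psi$, and
$$
\om(J_t,J_{tt})=\om(J_s,J_{ss})=0,\quad
\om(J_t,J_{st})=|a_t|^2,\quad \om(J_s,J_{st})=|b_s|^2.
$$
Differentiating $\om(J_s,J_t)=\psi$, we also get
$$
\om(J_t,J_{ss})=|b_s|^2-\psi_s,\qquad \om(J_s,J_{tt})=|a_t|^2+\psi_t.
$$
Set $D=\partial_s-m\partial_t$, so that $D\tau=0$. The field $DJ_3$ vanishes at
$\tau$, with derivative $Dc$. By eq.~\eqref{moving_eq},
\begin{gather*}
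\om(DJ,\partial_sDJ)=\al|Dc|^2,\qquad \om(DJ,\partial_tDJ)=\be|Dc|^2,\\
\om(DJ,J_t)=\be\ip{Dc}{c}.
\end{gather*}
We expand the left sides, and divide the first equation by $m$. The result is
\begin{align}
\be|Dc|^2&=m|a_t|^2-2|b_s|^2+\psi_s-(m_s/m)\psi, \label{one_eq}\\
\be|Dc|^2&=|b_s|^2-2m|a_t|^2-m\psi_t-m_t\psi, \label{two_eq}\\
\be\ip{Dc}{c}&=\psi. \label{three_eq}
\end{align}

{\em Step 3: The contradiction.}
By eqs.~\eqref{theta_block_eq} and~\eqref{est_eq}, $m_s/m$ and $m_t/m$ are $O(1)$
at $P$. Hence the right sides of eqs.~\eqref{one_eq} and~\eqref{two_eq} equal
$(m-1)\kappa$ and $(1-m)\kappa$, up to errors $(1+|m|)\,O(h)$. Since $\kappa>0$,
it follows that
\begin{equation} \label{m_eq}
m=1+O(h),\qquad \be|Dc|^2=O(h).
\end{equation}

By eqs.~\eqref{ratio_eq} and~\eqref{est_eq}, every eigenvalue $\la$ of $\La$
satisfies $\la/(1-\la)=m(1+O(h^2))$. So the eigenvalues are close to $1/2$, and
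they differ from each other by $O(h^2)$. By eq.~\eqref{ratio_eq} again, the
maximum of $g_3/g_1$ is at most $1+O(h^2)$ times its minimum. The point $P$ is
good and $\de(P)=O(h)$. Therefore $g_3\le(1+O(h^2))g_1$, and in particular
$|c|^2\le1+O(h^2)$.

Eq.~\eqref{moment_eq} with $i=3$ says that $\ip{K(\tau)}{c}=1$ for all $(s,t)$.
By Lemma~\ref{orth_lem}, $|K(\tau)|=1$, wherever the time $\tau$ may be. Hence
$$
|c|\ge1,\qquad |c-K(\tau)|^2=|c|^2-1=O(h^2),\qquad \ip{K(\tau)}{Dc}=0.
$$
By eq.~\eqref{forms_eq}, $\be|c|^2=g_2((1-\La)\xi,\xi)$, so $0<\be\le|b|^2\le2$.
Now eqs.~\eqref{three_eq} and~\eqref{m_eq} give
$$
\psi^2=\be^2\ip{Dc}{c-K(\tau)}^2\le\be\cdot\be|Dc|^2\cdot|c-K(\tau)|^2=O(h^3).
$$
But $\psi^2=\kappa^2h^2+O(h^3)$, by eq.~\eqref{est_eq}. For small $h$ this
contradicts $\kappa>0$.
\end{proof}

\subsection{Proofs of the two lemmas} \label{lemmas_sub}

\begin{proof}[Proof of Lemma~\ref{osc_lem}]
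We work in one unit sphere $S_xM$, near a point of $\Om'$. As we check below, for
small $h$ the fibre of $e$ through $P_h$ is approximated by
$$
\Sigma_v=\{p\in S_xM\text{ near }v:\ v\in E(p)\}.
$$
We study these sets first. Choose a smooth orthonormal frame
$p,w_1(p),\dots,w_d(p)$ of $E(p)$. For $\theta\in\R^d$, let $\Phi(p,\theta)$ be
the point of the projective space of $T_xM$ determined by
$p+\sum\theta_iw_i(p)$. On $\{\theta=0\}$ the map $\Phi$ is a local
diffeomorphism, so $(\Phi,\theta)$ are local coordinates. Let
$\partial_1,\dots,\partial_d$ be the derivatives in $\theta$ with $\Phi$ held
fixed. The fibre of $\Phi$ through $(v,0)$ parametrizes $\Sigma_v$. Let
$\cE_0(v)$ be the span of the vectors $\partial^Ip\,(v,0)$, over all
multi-indices $I\ne0$.

In an affine chart of the projective space, $\Phi$ is a rational function of
$\theta$ whose coefficients are smooth in $p$. By Cramer's rule, the same is true
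of the components of the vector fields $\partial_i$ in the coordinates
$(p,\theta)$. Hence, for fixed $p$, every $\partial^Ip$ is a rational function of
$\theta$, regular at $\theta=0$.

We claim that $v\in\cE_0(v)$ for a dense set of $v$. Suppose that
$v\notin\cE_0(v)$ on an open set. Shrinking it, we may assume that $\dim\cE_0(v)$
is constant, and that fixed derivatives $\partial^{I_1}p,\dots,\partial^{I_l}p$
give a basis of $\cE_0(v)$. For small $\theta$ the vectors
$p,\partial^{I_1}p,\dots,\partial^{I_l}p$ are then independent. Let
$\ell(p,\theta)$ be the unique vector in their span such that
$$
\ip{\ell}{p}=1,\qquad \ip{\ell}{\partial^{I_j}p}=0\quad(1\le j\le l).
$$
It is rational in $\theta$ for fixed $p$. On the fibre of $\Phi$ through $(v,0)$,
the Taylor coefficients of $p-v$ and of $\partial^{I_j}p$ lie in $\cE_0(v)$. So
the constant vector $\ell(v,0)$ satisfies the conditions defining $\ell$ as
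identities of Taylor series. Thus $\ell$ is constant to infinite order along this
fibre. Also, on the fibre $p+\sum\theta_iw_i(p)=\sqrt{1+|\theta|^2}\,v$.
Therefore the function
$$
f(p,\theta)=\Big\langle\ell(p,\theta),\,p+\sum\theta_iw_i(p)\Big\rangle
-\sqrt{1+|\theta|^2}
$$
vanishes on $\{\theta=0\}$ together with all $\partial^If$. This means that $f$
vanishes to infinite order along $\{\theta=0\}$. Fixing $p$, we conclude that
$\sqrt{1+|\theta|^2}$ has the Taylor series of a rational function. As $d\ge1$,
this is false. The claim follows.

Let $\Om''$ be the set of $v\in\Om'$ with $v\in\cE_0(v)$, and let $v\in\Om''$. By
eq.~\eqref{coord_eq}, the maps $\Psi_h(p,\zeta)=\Psi(p,h\zeta)/h$ extend smoothly
to $h=0$. They satisfy $\Psi_0(p,\zeta)=\zeta$ and $\Psi_h(v,v)=v$, and $\Psi_0$
is a submersion at $(v,v)$. By the implicit function theorem, the sets
$\Psi_h^{-1}(v)$ have parametrizations $(p_h(\theta),\zeta_h(\theta))$, centered
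at $(v,v)$ and smooth in $(h,\theta)$. For $h>0$ they describe the fibre of $e$
through $P_h$, while $p_0$ parametrizes $\Sigma_v$. Since $v\in\cE_0(v)$, some
finite linear combination of derivatives of $p_0$ at $0$, of positive order,
equals $v$. The same combination of derivatives of $p_h$ belongs to $\cE(P_h)$
and equals $v+O(h)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{orth_lem}]
Let $v\in\Om'$. Each $P_h$ is a limit of good points. By
eq.~\eqref{theta_block_eq} and continuity, $\Theta^{-1}\partial_t\Theta$ is
scalar at $P_h$. Letting $h\to0$ in eq.~\eqref{theta_short_eq}, we see that $H$
is scalar. In other words, there is a continuous function $\nu$ on $\Om'$ such
that
$$
\ip{\tilde K(0)}{K'(0)}=\nu(v)\ip{\tilde K(0)}{K(0)}\qquad(K,\tilde K\in N(v)).
$$
By eq.~\eqref{short_eq}, $g_2/g_1=1-2\nu(v)h+O(h^2)$ at $P_h$. The first
inequality in eq.~\eqref{good_eq} passes from good points to $P_h$, because $\de$
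is upper semicontinuous. For $v\in\Om''$, Lemma~\ref{osc_lem} turns it into
$1-2\nu(v)h\le1+O(h^2)$. So $\nu\ge0$ on $\Om''$, and hence on $\Om'$.

Reversing the orientation of a geodesic preserves $N$ and $\Om'$, and changes the
sign of $K'$. Thus $\nu(-v)=-\nu(v)$, and $\nu=0$. The lemma follows, since
$\Om'$ is dense in the invariant set $\Om_+$.
\end{proof}

\section{Manifolds of finite volume} \label{finite}

\subsection{Recurrence and flatness} \label{recur_sub}

\begin{thm} \label{flat_thm}
Let $M$ have finite volume and satisfy {\em (G)} and {\em (C)}. Then $M$ is flat.
\end{thm}

\begin{proof}
By Theorem~\ref{parallel_thm}, the spaces $E(p)$ are defined for all $p\in\Om$,
and they are parallel along geodesics. By the Poincar\'e recurrence theorem,
recurrent vectors are dense in $SM$. Let $v\in\Om$ be recurrent. We will show
that $d(v)=n-1$. Then every vector orthogonal to $v$ extends to a parallel Jacobi
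field, so all planes containing $v$ have zero curvature. By density, this proves
the theorem.

Set $x=\pi v$, and use the coordinates $(p,\zeta)$ on $Z^x$ from
section~\ref{short_sub}. For $\eta\in T_xM$ with $|\eta|>1$, set
$p=\eta/|\eta|$ and $q=\phi_{|\eta|}p$. Then $(p,q)\in\cR$ and
$\pi q=\exp_x\eta$. If $K$ is a parallel Jacobi field, then $rK(r)$ is a Jacobi
field as well. Hence, for $p\in\Om$, the differential of $\exp_x$ at $\eta$ maps
$E(p)$ onto $E(q)$ by parallel translation. Moreover, if $\eta$ moves with a
velocity $\dot\eta\in E(p)$, then in the Sasaki metric
\begin{equation} \label{speed_eq}
|\dot p|\le|\dot\eta|,\qquad |\dot q|\le2|\dot\eta|.
\end{equation}

For small $\ep>0$, let $W\subset T_xM$ be the open set of $\eta$ such that
$|\eta|>1$ and both $p$ and $q$ are at distance less than $\ep$ from $v$. For
$\eta\in W$ the point $(p,q)$ lies in the coordinate domain of $Z^x$. If
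$y=\pi q\ne x$, let $G$ be the orthogonal projection onto $E(q)$ of the gradient
of $\dist(x,\cdot)$ at $y$. By eq.~\eqref{coord_eq}, this gradient is close to
$\zeta/|\zeta|\in E(p)$, and $E(q)$ is close to $E(p)$. We choose $\ep$ so small
that $|G|\ge1/2$.

On $W\setminus\exp_x^{-1}(x)$ consider the vector field whose value at $\eta$ is
the vector of $E(p)$ that is sent to $-G/|G|^2$. Its length is at most $2$, and
along its trajectories $\dist(x,\exp_x\eta)$ decreases at unit rate. Choose
$T>1+\ep$ such that $\phi_Tv$ is within $\ep/10$ of $v$, and follow the
trajectory of $\eta=Tv$. It exists for time at most $\ep/10$, so it converges to
some $\eta_*$. By eq.~\eqref{speed_eq}, $\eta_*\in W$. As the trajectory cannot
be continued, $\exp_x\eta_*=x$.

On $W$, the coordinate $\zeta$ is a smooth section of the bundle with fibres
$E(p)$, whose rank is $d+1$. By eq.~\eqref{coord_eq}, its zero set is
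$W\cap\exp_x^{-1}(x)$. At $\eta_*$ we have $q=p$, and the derivative of $\zeta$
in the directions of $E(p)$ is the parallel translation $E(p)\to E(q)=E(p)$. This
map is onto. Therefore, near $\eta_*$, the set $\exp_x^{-1}(x)$ is a manifold of
dimension $n-d-1$. By (C), $d=n-1$.
\end{proof}

\subsection{Examples: The role of the hypotheses} \label{exam_sub}
On a round sphere, two points that are neither equal nor antipodal have just two
connecting geodesics. So the sphere satisfies (G), but not (C). A compact
hyperbolic manifold satisfies (C), but by \cite{GS} it has no secure
configurations. Hyperbolic space is secure and not flat, and its volume is
infinite. Thus none of the three hypotheses of Theorem~\ref{flat_thm} can be
dropped.

Every manifold without conjugate points satisfies (C). If such a manifold has
finite volume and is not flat, then, by Theorem~\ref{flat_thm}, its insecure
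configurations form a set of the second category.

\subsection{The characterization of secure manifolds} \label{main_sub}

\begin{thm} \label{main_thm}
A complete, connected Riemannian manifold of finite volume is secure if and only
if it is flat. In particular, this holds for all compact Riemannian manifolds
without boundary.
\end{thm}

\begin{proof}
A secure manifold satisfies (G), and by Lemma~\ref{LS_lem} it satisfies (C). By
Theorem~\ref{flat_thm}, it is flat. Conversely, a complete flat manifold is
isometric to a flat Euclidean vector bundle over a compact flat manifold
\cite[Chapter 3]{W}. So it is compact if its volume is finite, and
Proposition~\ref{flat_prop} applies.
\end{proof}

Collecting Lemma~\ref{LS_lem}, Proposition~\ref{flat_prop} and the last two
theorems, we obtain the following list.

\begin{corol} \label{main_cor}
For a complete, connected Riemannian manifold $M^n$ of finite volume, each of the
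statements below implies the others.

\noindent 1. $M$ is secure.

\noindent 2. $M$ is uniformly secure, with a number of blocking points bounded in
terms of $n$ alone.

\noindent 3. The secure configurations form a residual set, and any two points of
$M$ are joined by at most countably many geodesics.

\noindent 4. $M$ is compact and flat.
\end{corol}

\end{document}
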